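\documentclass{amsart}
\usepackage{geometry,amssymb,amsmath,amsthm,hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\spec}{\mathrm{Spec}}
\newcommand{\st}{\mathrm{Stack}}
\newcommand{\tmf}{\mathrm{tmf}}
\newcommand{\otop}{\mathcal{O}^{\mathrm{top}}}
\newcommand{\Wr}{\mathrm{Wr}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\vol}{\mathrm{vol}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}

\begin{document}

\title{The spectra $eo_{p-1}$ and their homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
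For every prime $p\geq 5$ we construct the connective higher real $K$-theory
$eo_{p-1}$, a homotopy commutative ring spectrum whose Adams--Novikov $E_2$-term
is the cohomology of the moduli stack of curves
$y^{p-1}=x^p+a_1x^{p-1}+\dots+a_p$. We prove a gap theorem and an analog of
Wood's theorem, and we compute the mod $p$ homology. We then show that this stack
comes from an $E_\infty$-ring exactly when $p\leq 7$. This gives $E_\infty$ analogs
of $\tmf$ at heights four and six.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Results}
Fix a prime $p$, and put $n=p-1$ and $q=2n$. Consider the curves
\begin{equation}\label{curve}
y^{n}=f(x),\qquad f(x)=x^p+a_1x^{p-1}+\dots+a_p,
\end{equation}
up to the substitutions $x\mapsto\lambda^nx+r$, $y\mapsto\lambda^py$. Their moduli
stack $M$ over $\Z_p$ is presented by the graded Hopf algebroid $(A,A[r])$, where
\[ A=\Z_p[a_1,\dots,a_p],\qquad |a_i|=qi,\quad |r|=q. \]
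Gorbounov and Mahowald \cite{GM} split a one-dimensional summand off the formal
Jacobian of \eqref{curve}. This gives a map from $M$ to the moduli stack $M_{FG}$
of formal groups.

For $p=2$ and $p=3$, $M$ is the stack associated to the $p$-completion of $ko$ and
of $\tmf$, respectively. For larger $p$ it has long been expected to come from a
spectrum $eo_{p-1}$, a connective version of the Hopkins--Miller spectrum
$EO_{p-1}$. Hill \cite{Hill,HillThesis} made extensive computations with this
conjectural spectrum. Our first result is that it exists.

\begin{theorem}\label{main}
For each $p\geq5$ there is a connective, $p$-complete, homotopy commutative ring
spectrum $eo=eo_{p-1}$ whose associated stack is $M$. In particular, its
Adams--Novikov spectral sequence has the form
\[ \mathrm{Ext}^{s,t}_{A[r]}(A,A)\Longrightarrow\pi_{t-s}\,eo. \]
The ring spectrum $EO_{p-1}$ is a direct factor of $L_{K(n)}eo$.
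\end{theorem}

The structural facts about $\tmf$ in \cite{Mathew} have analogs for $eo$. Let
$X=\mathrm{Sym}^{n}(S^0\cup_{\alpha_1}e^q)$, a $p$-local complex with one cell in each
of the dimensions $0,q,\dots,nq$. Let $v_i\in A$ be the images of the Hazewinkel
generators.

\begin{theorem}\label{structure}
Let $p\geq5$.
\begin{enumerate}
\item (Wood theorem) $\pi_*(eo\wedge X)\simeq\Z_p[a_1,\dots,a_n]$. This ring is
finite and free over $\Z_p[v_1,\dots,v_n]$.
\item (Gap theorem) The spectrum $eo$ is the connective cover of $L_n\,eo$. The
highest nonzero negative homotopy group of $L_n\,eo$ is in degree $-(p+2)n^2-n$.
\item (Homology) With $|t_i|=2p^i-2$ and $|\tau_i|=2p^i-1$, there is an isomorphism
of algebras
\[ H_*(eo;\F_p)\simeq A/(p,v_1,\dots,v_n)\otimes\F_p[t_2,t_3,\dots]\otimes
\Lambda(\tau_p,\tau_{p+1},\dots). \]
\end{enumerate}
\end{theorem}

We also determine when the multiplication can be made $E_\infty$.

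\begin{theorem}\label{einfty}
For $p=5$ and $p=7$, the multiplication on $eo_{p-1}$ refines to an
$E_\infty$-structure. For $p\geq11$, no $E_\infty$-ring has $M$ as its associated
stack over $M_{FG}$.
\end{theorem}

The list of $E_\infty$-rings realizing $M$ thus begins with $ko$ and $\tmf$,
continues with $eo_4$ and $eo_6$, and stops there.

\subsection{Methods}
Let $U\subset M$ be the open substack where the formal group has height at most
$n$. It is flat over $M_{FG}$. In characteristic $p$ it has just one point with an
automorphism of order $p$, the curve $y^n=x^p-x$. The completion of $U$ at this
point is realized by $EO_{p-1}$.

The cokernel of the map from $\cO_U$ to its completion therefore lives on a tame
stack, and has injective dimension at most $n+1$. It is also concentrated in
degrees divisible by $q=2n$. A comodule with these two properties is realized by a
spectrum $Z$, and maps into $Z$ from spectra with similarly sparse homology are
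determined by homology. The fiber $T$ of the resulting map $EO_{p-1}\to Z$ realizes
$U$ and inherits a multiplication. We define $eo$ to be its connective cover. The
gap theorem comes from the differentials for $EO_{p-1}$, and the remaining
computations follow from it.

Theorem~\ref{einfty} depends on what happens when two roots of $f$ collide. The
corresponding period behaves like $\Delta^{1/2-1/n}$, where $\Delta$ is the
discriminant. We show that an $E_\infty$-structure forces $\frac12-\frac1n$ to be the
reciprocal of an integer, which for even $n\geq 4$ means $n=4$ or $6$. In these two
cases the period map becomes \'etale on a tamely ramified cover, and Lurie's theorem
applies away from a single cusp. We fill in the cusp $K(1)$-locally.

Section 2 collects the homotopy theory we need. Section 3 studies the stack $M$.
Section 4 constructs $eo$ and proves Theorems~\ref{main} and~\ref{structure}.
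Section 5 proves Theorem~\ref{einfty}.

\subsection{Previous work}
The curves \eqref{curve}, their formal groups, and their relation to $EO_{p-1}$ are
due to Gorbounov and Mahowald \cite{GM}. Proposition~\ref{fg} and
Lemma~\ref{versal} are essentially theirs; we include short proofs. Hill
\cite{Hill} computed the cohomology of $M$ at $p=5$, together with the homotopy
groups that $eo_4$ should have. The passage from a gap theorem to a Wood theorem,
and from there to the stack and the homology, follows Mathew's treatment
\cite{Mathew} of results of Hopkins and Mahowald. There the gap theorem for
$\mathrm{Tmf}$ is an input; a complete proof of it is in \cite{CDN}. The realization
of sparse comodules goes back to Bousfield \cite{Bousfield}.

Behrens and Hopkins \cite{BH} showed that, for odd $p$, the spectrum $EO_{p-1}$
occurs in the $K(n)$-localization of a spectrum of topological automorphic forms
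\cite{BL} only when $p\leq7$. The same primes appear in Theorem~\ref{einfty}, through
the half-integrality condition of Mostow \cite{Mostow} in the theory of Deligne and
Mostow \cite{DM}. Cyclic covers of the line were used to study topological
automorphic forms by von Bodecker and Thyssen \cite{vBT}. The use of the operation
$\theta$ as a test for $E_\infty$-structures is taken from Lawson and Naumann
\cite{LN}, and the treatment of the cusp adapts Hopkins's presentation of
$L_{K(1)}\tmf$ \cite{Hopkins}.

\section{Comodules and spectra}

From now on $p\geq5$, so $n\geq4$. All spectra and stacks are localized at $p$.

\subsection{Stacks and spectra}
Let $E=E(n)$ be Johnson--Wilson theory. Evenly graded $BP_*BP$-comodules are
quasi-coherent sheaves on $M_{FG}$, and evenly graded $E_*E$-comodules are
quasi-coherent sheaves on the open substack $M_{FG}^{\leq n}$ \cite{Naumann}. If $R$
is a homotopy commutative ring spectrum with $BP_*R$ even, then $\st(R)$ is the stack
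affine over $M_{FG}$ defined by the comodule algebra $BP_*R$.

We write $H^{s,t}(Y,\mathcal F)=H^s(Y,\mathcal F\otimes\omega^{t/2})$. If
$g\colon Y\to M_{FG}^{\leq n}$ is flat and affine, and $W$ is an $E$-local spectrum with
$E_*W=g_*\mathcal F$, then the $E$-based Adams spectral sequence runs
\begin{equation}\label{anss}
H^{s,t}(Y,\mathcal F)\Longrightarrow\pi_{t-s}W.
\end{equation}
It converges strongly, with a horizontal vanishing line \cite[Ch.~8]{Ravenel}. We
call a graded group \emph{sparse} if it is concentrated in degrees divisible by $q$.
If $E_*W$ is sparse, then $d_r=0$ in \eqref{anss} unless $r\equiv1\pmod q$.

\begin{lemma}\label{realize}
Let $Q$ be a sparse $E_*E$-comodule of injective dimension at most $d$, where
$d\leq q-2$.
\begin{enumerate}
\item There is an $E$-local spectrum $Z$ with $E_*Z\simeq Q$.
\item For any such $Z$, and any $W$ with $E_*W$ sparse,
\[ [W,Z]=\mathrm{Hom}_{E_*E}(E_*W,Q),\qquad [\Sigma^kW,Z]=0\quad(1\leq k\leq q-1-d). \]
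\end{enumerate}
\end{lemma}
\begin{proof}
If $I$ is injective, the functor $\mathrm{Hom}_{E_*E}(E_*(-),I)$ is represented by an
$E$-local spectrum $Z_I$ with $E_*Z_I\simeq I$ \cite{Devinatz}. This settles $d=0$.

For $d>0$, choose an exact sequence $0\to Q\to I\to Q'\to0$ with $I$ sparse and
injective. By induction, $I\to Q'$ is realized by a map $Z_I\to Z'$, and its fiber
realizes $Q$. Conversely, any realization $Z$ of $Q$ maps to $Z_I$ with cofiber
realizing $Q'$. The long exact sequence gives (2).
\end{proof}

\subsection{Higher real $K$-theory}
Take a formal group of height $n$ over $\F_p$, and let $E_n$ be its Lubin--Tate
spectrum over $\F_{p^n}$. Let $G\simeq C_p\rtimes C_{n^2}$ be a Galois-stable group of
automorphisms of the formal group over $\F_{p^n}$. Put
$G'=G\rtimes\mathrm{Gal}(\F_{p^n}/\F_p)$ and $EO=EO_{p-1}=E_n^{hG'}$. We write $\doteq$
for equality up to a unit.

\begin{theorem}[Hopkins--Miller; see \cite{Nave,Heard}]\label{HM}
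In positive filtration, the $E_2$-term of the homotopy fixed point spectral sequence
for $EO$ has an $\F_p$-basis $\alpha^\epsilon\beta^j\Delta^k$, with
$\epsilon\in\{0,1\}$, $j\geq0$, $\epsilon+j>0$ and $k\in\Z$. The bidegrees $(s,t)$ of
$\alpha,\beta,\Delta$ are $(1,2n)$, $(2,2pn)$, $(0,2pn^2)$. Only $d_{2n+1}$ and
$d_{2n^2+1}$ are nonzero, and their nonzero values on these classes are
\begin{align*}
d_{2n+1}(\beta^j\Delta^k)&\doteq\alpha\beta^{j+n}\Delta^{k-1}&&(k\not\equiv0 \bmod p),\\
d_{2n^2+1}(\alpha\beta^j\Delta^k)&\doteq\beta^{j+n^2+1}\Delta^{k-n}&&(k\equiv-1\bmod p).
\end{align*}
\end{theorem}

The choice of formal group does not matter here, since the statement can be checked
after extending the residue field to $\overline\F_p$.

The map $EO\to E_n$ is a faithful Galois extension \cite{MM}, so
$E\wedge EO\simeq(E\wedge E_n)^{hG'}$. The group $G'$ acts freely on
$\spec(E_*E_n)$. Hence $E_*EO$ is the pushforward of the structure sheaf of
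\[ \widehat U=\spec(\pi_0E_n)/G'. \]
From $E_2$ on, the spectral sequence of Theorem~\ref{HM} is \eqref{anss} for $EO$: both
map, isomorphically on $E_2$, to the spectral sequence of the bicosimplicial spectrum
$E^{\wedge\bullet+1}\wedge F(G'^{\bullet}_+,E_n)$.

\section{The stack $M$}

This section is algebraic. We describe the formal group on $M$, a $p$-fold cover of
$M$, and the one point at which $M$ is wild. Write $\Delta\in A$ for the discriminant
of $f$, which has degree $2pn^2$, and $M^\circ=M[\Delta^{-1}]$.

\subsection{The formal group}
The curve \eqref{curve} has one point at infinity, with a local parameter $z$ such
that $x=z^{-n}$. In this parameter,
\begin{equation}\label{log}
-\frac1n\int\frac{dx}{y}=\int_0^z(1+a_1u^n+\dots+a_pu^{pn})^{-1/n}\,du .
\end{equation}
The group $\mu_n$ acts on $y$. Let $\chi$ be the character by which it acts on $dx/y$.
This character takes values in $\Z_p^\times$, so it cuts out a summand of the formal
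group and of the $p$-divisible group of the Jacobian $J$.

\begin{proposition}\label{fg}
The series \eqref{log} is the logarithm of a formal group law over $A$, and defines a
map $M\to M_{FG}$. Over $M^\circ$ this formal group is $\widehat J^\chi$.
\end{proposition}
\begin{proof}
Over $A[\Delta^{-1}]$, the form $dx/y$ spans the $\chi$-part of the holomorphic
differentials, and it does not vanish at infinity. So $\widehat J^\chi$ has dimension
one, and the Abel--Jacobi map identifies it with the formal neighborhood of infinity.
The group law with logarithm \eqref{log} therefore has coefficients in
$A[\Delta^{-1}]\cap A[1/p]=A$. A translation of $x$ fixes $dx/y$ and changes $z$ by an
integral strict substitution.
\end{proof}

\begin{lemma}\label{height}
Over an algebraically closed field $k$ of characteristic $p$, the formal group has
height at most $n$, unless $f=(x-r)^p$. In that case it is additive.
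\end{lemma}
\begin{proof}
The last assertion is clear from \eqref{log}, which also gives $v_1=-a_1/n$. If
$f=(x-r)^n(x-s)$ with $r\neq s$, then $a_1=r-s$, so the height is one.

Otherwise all roots have multiplicity less than $n$. Lift $f$ to $W(k)$ with the same
multiplicities. The normalization of \eqref{curve} is then smooth over $W(k)$, and
$dx/y$ again spans the $\chi$-part of its holomorphic differentials. As before, our
formal group is the identity component of $J[p^\infty]^\chi$. The height of this
$p$-divisible group is the rank of the $\chi$-part of $H^1$, which is one less than
the number of distinct roots.
\end{proof}

\subsection{A $p$-fold cover of $M$}
Let $B=A/(a_p)=\Z_p[a_1,\dots,a_n]$. The map $\spec(B)/\G_m\to M$ classifies a choice
of root of $f$. Its pullback to $\spec(A)$ is $\spec(A[r]/(f(r)))$, so it is finite
and flat of degree $p$. Let $\cX$ be the pushforward of its structure sheaf, and let
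$I=(p,v_1,\dots,v_n)$.

\begin{proposition}\label{basic}
\begin{enumerate}
\item The map $M\to M_{FG}$ is affine. The corresponding comodule algebra is
$\widetilde A=A[t_2,t_3,\dots]$.
\item The sequence $p,v_1,\dots,v_n$ is regular on $M$, and $B$ is finite and free over
$\Z_p[v_1,\dots,v_n]$. For $k>n$ we have $v_k\in I$.
\item The pullback of $BP_*X$ to $M$ is $\cX$, and there is an exact sequence
\begin{equation}\label{periodic}
0\to\cO\to\cX\to\Sigma^q\cX\to\Sigma^{pq}\cO\to0 ,
\end{equation}
where $\Sigma$ denotes a shift of the grading.
\end{enumerate}
\end{proposition}
\begin{proof}
We have $\spec(A)\times_{M_{FG}}\spec(BP_*)=\spec(A[t_1,t_2,\dots])$, with the usual
gradings. Translation by $r$ replaces $z$ by $z-(r/n)z^p+\cdots$, so it adds a unit
multiple of $r$ to $t_1$. The translations therefore act freely, with slice $t_1=0$.
This proves (1).

By Lemma~\ref{height}, $I$ cuts out the origin of $\spec(B/p)$. So $p,v_1,\dots,v_n$ is
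a homogeneous system of parameters in the regular ring $B$. This gives regularity and
freeness. The top degree of $B/I$ is $\sum_{i\leq n}(|v_i|-qi)$, which is less than
$|v_{n+1}|$. Hence $v_k\in IB$ for $k>n$. Both statements descend to $M$, because the
ideals $(p,v_1,\dots,v_k)$ are invariant.

Finally, $BP_*X$ is spanned by $1,t_1,\dots,t_1^{n}$. Its pullback is the module of
polynomials in $r$ of degree at most $n$, which maps isomorphically to $A[r]/(f(r))$.
The middle map in \eqref{periodic} is $d/dr$ on these polynomials, and the last map
takes the coefficient of $r^n$.
\end{proof}

Let $U=M\setminus V(I)$. By Proposition~\ref{basic} and Landweber's criterion, the map
\[ g\colon U\to M_{FG}^{\leq n} \]
is flat and affine.

Let $M^\natural\subset U$ be the locus where $f$ is not of the form $(x-r)^p$. It
differs from $U$ by one point of characteristic zero. Its preimage in $\spec(B)/\G_m$
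is a weighted projective stack, so $M^\natural$ is proper over $\Z_p$. It is smooth of
relative dimension $n-1$. It is Deligne--Mumford, because an infinitesimal automorphism
in characteristic $p$ forces $f'=0$.

\subsection{The Artin--Schreier point}
In characteristic $p$, an automorphism of order $p$ is a translation. If
$f(x+r)=f(x)$ with $r\neq0$, then $f=x^p-r^nx+a_p$. So the only point of $M^\natural$ in
characteristic $p$ with such an automorphism is the point $P$ given by $f=x^p-x$. Its
automorphism group is $G=C_p\rtimes C_{n^2}$, which is defined over $\F_{p^n}$. It acts
faithfully on the formal group by Proposition~\ref{basic}(1).

\begin{lemma}\label{versal}
The formal group at $P$ has height $n$, and the completion of $M$ at $P$ carries its
universal deformation.
\end{lemma}
\begin{proof}
The family $a_n=-1$, $a_p=0$ is an \'etale chart at $P$. Let
$\mathfrak a=(a_1,\dots,a_{n-1})$ and $N_k=1+p+\dots+p^{k-1}$, so that
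$N_k\equiv k\pmod n$. Let $\ell_k$ be the coefficient of $z^{p^k}$ in \eqref{log}.
Modulo $\mathfrak a^2$,
\[ \ell_k\doteq p^{-k}\binom{-1-1/n}{(N_k-k)/n}a_k\quad(k<n),\qquad
\ell_n\doteq p^{-n}\binom{-1/n}{N_n/n}. \]
In base $p$ we have $-1/n=1+p+p^2+\cdots$ and
$(N_k-k)/n=\sum_{i=0}^{k-2}(k-1-i)p^i$. Counting borrows, Kummer's theorem shows that
the binomial coefficient in $\ell_k$ has valuation $k-1$, for $1\leq k\leq n$.
Hazewinkel's recursion gives $v_k\equiv p\ell_k\pmod{\mathfrak a^2}$ in this range. So
$v_n$ is a unit at $P$, and $p,v_1,\dots,v_{n-1}$ generate the maximal ideal.
\end{proof}

We use this formal group and this group $G$ to define $EO$ and $\widehat U$. By
Lemma~\ref{versal} there is a flat affine map $\iota\colon\widehat U\to U$ which is an
isomorphism over each infinitesimal neighborhood of $P$. Since $U$ and $U\otimes\F_p$
are integral, the map $\cO_U\to\iota_*\cO_{\widehat U}$ is injective and stays injective
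mod $p$. Define $\cQ$ by
\begin{equation}\label{Qseq}
0\to\cO_U\to\iota_*\cO_{\widehat U}\to\cQ\to0 .
\end{equation}
Then $\cQ$ is torsion-free. All three terms push forward to sparse comodules, because
$\mu_n\subset\G_m$ acts trivially on $A[r]$.

\begin{proposition}\label{injdim}
The comodule $g_*\cQ$ has injective dimension at most $n+1$. For each $k\geq1$, the
comodule $g_*\cQ/p^k$ has injective dimension at most $n$.
\end{proposition}
\begin{proof}
Let $V=M^\natural\setminus P$, with inclusion $j\colon V\to U$. This is a regular
Deligne--Mumford stack of dimension $n$, and the orders of its stabilizers are
invertible in their residue fields.

Every quasi-coherent sheaf $\mathcal F$ on $V$ has injective dimension at most $n$. Indeed,
for $\mathcal N$ coherent, the sheaf $\mathcal{E}xt^b(\mathcal N,\mathcal F)$ is supported in
dimension at most $n-b$, by regularity. Its cohomology can be computed on the coarse
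space, so it vanishes above degree $n-b$. Hence $\mathrm{Ext}^s(\mathcal N,\mathcal F)=0$ for
$s>n$.

The first map in \eqref{Qseq} is an isomorphism on local cohomology at $P$. So $\cQ$
has no local cohomology at $P$. If $\mathcal F$ is $\cQ/p^k$ or $\cQ/p^\infty$, it follows that
$\mathcal F=Rj_*j^*\mathcal F$. Since $g$ is flat and affine, for any even comodule $N$ we get
\[ \mathrm{Ext}^s(N,g_*\mathcal F)=\mathrm{Ext}^s_V(j^*g^*N,j^*\mathcal F)=0\qquad(s>n). \]
Finally, $g_*\cQ[1/p]$ is injective, as is every rational comodule. The sequence
$0\to\cQ\to\cQ[1/p]\to\cQ/p^\infty\to0$ gives the first assertion.
\end{proof}

\section{Construction of $eo$}

We first realize $U$ by an $E$-local ring spectrum $T$. We then prove a gap theorem for
$T$, which lets us identify its connective cover.

\subsection{The spectrum $T$}
We have $n+1\leq q-2$. By Lemma~\ref{realize} and Proposition~\ref{injdim}, there is an
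$E$-local spectrum $Z$ with $E_*Z=g_*\cQ$, and a unique map $EO\to Z$ realizing the second
map in \eqref{Qseq}.

\begin{definition}
Let $T$ be the fiber of $EO\to Z$, and let $eo=\tau_{\geq0}T$.
\end{definition}

By construction, $E_*T=g_*\cO_U$.

\begin{proposition}\label{ring}
There is a unique homotopy commutative and associative ring structure on $T$ for which
$T\to EO$ is a ring map.
\end{proposition}
\begin{proof}
Suppose $E_*W$ is sparse. By Lemma~\ref{realize}, the map $[W,T]\to[W,EO]$ is injective,
and its image consists of the maps which carry $E_*W$ into $E_*T$. This applies to
$W=T^{\wedge k}$ for every $k\geq0$, since $E_*T$ is flat over $E_*$. As $E_*T$ is a
subring of $E_*EO$, the unit and the product lift uniquely. The ring axioms can be
checked after mapping to $EO$.
\end{proof}

It follows that $eo$ is a homotopy commutative ring spectrum as well.

\subsection{The gap theorem}

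\begin{proposition}\label{gap}
We have $\pi_iT=0$ for $-2n^2\leq i<0$.
\end{proposition}
\begin{proof}
We show that the $E_\infty$-term of \eqref{anss} for $T$ vanishes in these stems. Let
$t-s=i$ lie in the stated range.

\emph{Filtration $s\leq n+2$.} Here $t\leq n+1$ and $q\mid t$, so $t\leq0$. The cobar
complex of $(A,A[r])$ shows that $H^{s,t}(M,\cO)=0$. By regularity, the local cohomology
of $\cO_M$ along $V(I)$ is a single sheaf $\mathcal L$, in degree $n+1$. So there is an
injection
\[ H^{s,t}(U,\cO)\hookrightarrow H^{s-n,t}(M,\mathcal L). \]
Splicing copies of \eqref{periodic} resolves $\mathcal L$ by the acyclic sheaves
$\mathcal L\otimes\cX$, shifted by $0,q,pq,\dots$. The sections of $\mathcal L\otimes\cX$ are
$H^{n+1}_I(B)$, whose top degree is $-\sum_{m\leq n}qm=-pn^2$. Thus a nonzero class
would have $n\leq s\leq n+2$ and $t\leq-pn^2+pq$. Its stem would be at most
$-pn(n-2)-n$, which is less than $-2n^2$ because $n\geq4$.

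\emph{Filtration $s\geq n+3$.} By \eqref{Qseq} and Proposition~\ref{injdim}, the map
$E_2(T)\to E_2(EO)$ is onto in filtration $\geq n+2$ and bijective in filtration
$\geq n+3$. The first possible differential is $d_{2n+1}$. On the page after it, the map
is therefore onto in filtration $\geq n+2$ and bijective in filtration $\geq3n+3$. Any
later differential for $T$ has length at least $4n+1$, so it lands in the bijective
range. By Theorem~\ref{HM}, there are no further differentials for $T$ before
$d_{2n^2+1}$.

Let $x\in E_2^{s,t}(T)$ be a nonzero permanent cycle. Its image is a permanent cycle, and
is a unit multiple of some $\alpha^\epsilon\beta^j\Delta^{-k}$. Since the stem is
negative, $k\geq1$. Writing $j=kn+m$, the stem is
\[ -2nk+m(2pn-2)+\epsilon(2n-1). \]
If $m\leq-1$, this is at most $-2nk-2n^2+1<-2n^2$. Hence $j\geq kn$. By
Theorem~\ref{HM}, a permanent cycle is of one of two kinds.
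\begin{itemize}
\item $\epsilon=1$ and $k\not\equiv1\pmod p$. Then $k\geq2$, and the class is hit by
$d_{2n+1}$ on $\beta^{j-n}\Delta^{1-k}$, which has filtration at least $2n$.
\item $\epsilon=0$ and $p\mid k$. Then $j\geq n^2+n$, and the class is hit by
$d_{2n^2+1}$ on $\alpha\beta^{j-n^2-1}\Delta^{n-k}$, which has filtration at least
$2n-1$.
\end{itemize}
In both cases the source has filtration at least $n+2$, so it lifts to the same page for
$T$. The target lies in the range where the comparison map is injective on that page.
So $x$ is a boundary.
\end{proof}

\begin{proposition}\label{wood}
We have $eo\wedge X\simeq\tau_{\geq0}(T\wedge X)$, with homotopy $B$. The highest nonzero
negative homotopy group of $T$ is in degree $-(p+2)n^2-n$.
\end{proposition}
\begin{proof}
By Proposition~\ref{basic}(3), the $E_2$-term of \eqref{anss} for $T\wedge X$ is the
cohomology of $\spec(B)\setminus V(I)$. It consists of $B$ in filtration $0$ and
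$H^{n+1}_I(B)$ in filtration $n$. The spectral sequence collapses, so
\begin{equation}\label{TX}
\pi_*(T\wedge X)=B\oplus\Sigma^{-n}H^{n+1}_I(B).
\end{equation}
The second summand has top degree $-pn^2-n$.

The complex $X$ has dimension $2n^2$. By Proposition~\ref{gap}, $(\tau_{<0}T)\wedge X$ has
homotopy only in negative degrees, while $eo\wedge X$ is connective. These are therefore
the two truncations of $T\wedge X$. The top homotopy group of $(\tau_{<0}T)\wedge X$ is that
of $\tau_{<0}T$, shifted up by $2n^2$, which gives the last assertion.
\end{proof}

\subsection{The stack for $eo$}

\begin{proof}[Proof of Theorem~\ref{main} and of Theorem~\ref{structure}(1),(2)]
The spectral sequence \eqref{anss} for $T\wedge BP$ collapses in the same way, and gives
\[ BP_*T=\widetilde A\oplus\Sigma^{-n}H^{n+1}_I(\widetilde A). \]
The two summands lie in degrees congruent to $0$ and to $n$ mod $q$. The projection to
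$\widetilde A$ is the edge map, which is a map of comodule algebras.

By \eqref{TX}, the homotopy groups of $eo\wedge X$ and of $(\tau_{<0}T)\wedge X$ lie in
degrees congruent to $0$ and to $n$ mod $q$, respectively. The same holds for their
$BP$-homology, because the cells of $BP$ have dimensions divisible by $q$. As $BP\wedge X$
is a sum of copies of $BP$ shifted by multiples of $q$, it also holds for $BP_*eo$ and
$BP_*(\tau_{<0}T)$. The long exact sequence now identifies $BP_*eo$ with the sparse part
of $BP_*T$, which is $\widetilde A$. Thus $\st(eo)=M$.

The Adams--Novikov spectral sequence of $eo$ has finitely many nonzero groups in each
stem, each finitely generated over $\Z_p$. So $eo$ is $p$-complete. The map $eo\to T$ is
an isomorphism on $E$-homology, so $T=L_n\,eo$. Together with Propositions~\ref{basic}
and~\ref{wood}, this proves Theorem~\ref{structure}(1),(2).

The height $n$ locus of $U$ is finite, so $P$ defines an idempotent $e$ in the $E_2$-term
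of the $K(n)$-local Adams--Novikov spectral sequence for $T$. The equation
$d_re=2e\,d_re$ forces $d_re=0$. The classes of positive filtration form a nilpotent
ideal, so $e$ lifts to an idempotent in $\pi_0L_{K(n)}T$. The corresponding factor maps to
$EO$ by an isomorphism on Morava modules, hence by an equivalence.
\end{proof}

\begin{remark}
Unlike the case of $\tmf$, there can be other factors. At $p=5$, B\'ezout's theorem on
the cover gives the height four locus of $U$ the degree
$\frac15\cdot\frac{4\cdot24\cdot124}{4\cdot8\cdot12\cdot16}=\frac{31}{80}$, of which $P$
accounts for $\frac1{80}$.
\end{remark}

\subsection{The mod $p$ homology of $eo$}

\begin{proof}[Proof of Theorem~\ref{structure}(3)]
Let $P(k)=BP/(p,v_1,\dots,v_{k-1})$. At odd primes these form a sequence of homotopy
commutative ring spectra \cite{Strickland}, with colimit $H\F_p$. By
Proposition~\ref{basic}, $P(n+1)_*eo=\widetilde A/I$, and $v_k$ is zero in this ring for
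every $k>n$.

So, for $k>n$, $v_k$ is zero in the ring $P(k)_*eo$. The cofiber sequence for
multiplication by $v_k$ then shows that $P(k+1)_*eo$ is free over $P(k)_*eo$ on $1$ and a
class $\tau_k$ of degree $2p^k-1$. This class has square zero, since its degree is odd.
Passing to the colimit gives the result.
\end{proof}

\section{$E_\infty$-structures}

Both halves of Theorem~\ref{einfty} rest on one formula for the Kodaira--Spencer map,
which we establish first. Set
\[ c=\frac12+\frac1n=\frac{p+1}{2n},\qquad e=\frac1{1-c}=\frac{2n}{n-2}. \]
Then $e=4$ for $p=5$, $e=3$ for $p=7$, and $e$ is not an integer for $p\geq11$.

\subsection{The Wronskian}
Let $\cH$ be the $\chi$-part of the de Rham cohomology of \eqref{curve} over $M^\circ$. It
has rank $n$, contains $\omega$, and carries the Gauss--Manin connection. For a section $s$
of $\omega$ and local coordinates $x_i$, the expression
\[ s\wedge\nabla_{\partial_1}s\wedge\dots\wedge\nabla_{\partial_{n-1}}s\otimes
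dx_1\cdots dx_{n-1} \]
defines a linear map $\Wr\colon\omega^{n}\to\det\cH\otimes\Omega^{n-1}$. It is invertible
exactly where the Kodaira--Spencer map is.

Contracting $da_1\cdots da_p$ with the vector fields of translation and scaling gives a
generator $\vol$ of $\Omega^{n-1}\otimes\omega^\kappa$ on $M^\natural$, where
$\kappa=n\bigl(\tfrac{p(p+1)}2-1\bigr)$.

\begin{lemma}\label{wronskian}
For some $m\geq1$ with $mc\in\Z$, there is a horizontal generator $\delta$ of $(\det\cH)^m$ on
$M^\circ\otimes\Q_p$ such that
\[ \Wr^m=\Delta^{-mc}\,\vol^m\,\delta. \]
\end{lemma}
\begin{proof}
The monodromy of $\cH$ is defined over $\Z[\mu_n]$, and preserves a nondegenerate
hermitian form at each complex embedding. Its determinants are therefore roots of unity.
As the connection has regular singularities, a power $(\det\cH)^m$ has an algebraic
horizontal generator $\delta$.

By \cite[Prop.~3.9]{DM}, the period map of $\cH$ is \'etale in characteristic zero, so
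$\Wr$ is invertible there. Hence $\Wr^m/(\vol^m\delta)$ is a unit of $A[1/p,\Delta^{-1}]$,
that is, a constant times a power of $\Delta$. It is a section of $\omega^{-m(\kappa+n)}$,
while $\Delta$ is a section of $\omega^{pn^2}$. The exponent is therefore
$-m(\kappa+n)/pn^2=-mc$. We absorb the constant into $\delta$.
\end{proof}

We will also need the ordinary locus $M^{\mathrm{ord}}$, the $p$-completion of
$M[a_1^{-1}]$. There one can normalize $a_1=1$ and $a_2=0$, uniquely up to $\mu_n$. Thus
\begin{equation}\label{ord}
M^{\mathrm{ord}}=\mathrm{Spf}(D)\times B\mu_n,\qquad D=\Z_p[b_3,\dots,b_p]^\wedge_p ,
\end{equation}
where $b_i$ is the normalized value of $a_i$.

\subsection{The primes $p\geq11$}

\begin{proof}[Proof of the second assertion of Theorem~\ref{einfty}]
Let $R$ be an $E_\infty$-ring with $\st(R)\simeq M$ over $M_{FG}$. By \eqref{ord} and the
$E(1)$-based Adams spectral sequence, $\pi_0L_{K(1)}R=D$. This ring therefore carries a
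lift of Frobenius $\varphi(x)=x^p+p\theta(x)$.

By Lemma~\ref{versal}, the factor of $\pi_0L_{K(n)}(E_n\wedge R)$ belonging to $P$ is the
completion of an ind-\'etale $\pi_0E_n$-algebra, with a tautological augmentation.
Inverting the idempotents of augmentation $1$ and completing gives $E_n$. So there is an
$E_\infty$-map $R\to E_n$ inducing the chart $\spec(\pi_0E_n)\to M$. It gives a
$\varphi$-equivariant injection
\[ D\to\widehat D=\pi_0L_{K(1)}E_n=(\pi_0E_n)[v_1^{-1}]^\wedge_p , \]
where we trivialize $\omega$ over $\pi_0E_n$ to regard $v_1$ as a function.

On $\widehat D$ the map $\varphi$ classifies the quotient of $\G=J[p^\infty]^\chi$ by its
canonical subgroup (\cite{AHS}; see \cite[\S2]{LN}). Thus there is an isogeny
$\G\to\varphi^*\G$ lifting Frobenius. Since $\cH$ is the Dieudonn\'e module of $\G$, we get a
horizontal map $F\colon\varphi^*\cH\to\cH$, invertible after inverting $p$, which carries
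$\varphi^*\omega$ into $\omega$. We record two properties.
\begin{itemize}
\item $(\det F)^m$ carries $\varphi^*\delta$ to a nonzero constant times $\delta$, since
both are horizontal.
\item $F^{\otimes n}$ carries $\varphi^*a_1$ to $p^nu\,a_1$ with $u\in D^\times$. Indeed, a
formal group of height one over $D$ has a unique homomorphism to its pullback along
$\varphi$ lifting Frobenius, and its derivative is $p$ times a unit. By uniqueness it agrees
with our isogeny on formal groups, after adjoining an $n$th root of $a_1$.
\end{itemize}
The Wronskian is compatible with $F$ and with pullback along $\varphi$. Let
$\mathrm{Jac}\in D$ be the Jacobian determinant of $\varphi$. Lemma~\ref{wronskian} gives
\[ \mathrm{Jac}^m\cdot\varphi(\Delta)^{-mc}=u'\Delta^{-mc}, \]
with $u'$ a constant times a unit of $D$. Let $\Theta$ be the reduced divisor $\Delta=0$ of
$\spec(D[1/p])$. We obtain
\begin{equation}\label{RH}
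\mathrm{div}(\mathrm{Jac})=c\,(\varphi^*\Theta-\Theta).
\end{equation}

The map $\varphi$ is finite and flat, and we are in characteristic zero. So if a prime
divisor has multiplicity $k\geq1$ in $\varphi^*\Theta$, it has multiplicity $k-1$ in
$\mathrm{div}(\mathrm{Jac})$. If it lies in $\Theta$, then \eqref{RH} gives
$k-1=c(k-1)$, so $k=1$. If it does not, then $k-1=ck$, so $k=e$.

For $p\geq11$ the second case is impossible. Then $\varphi(\Delta)$ divides $\Delta$ in
$D[1/p]$, and hence in $D$, because $\varphi(\Delta)$ is nonzero mod $p$. Reducing mod $p$
shows that $\Delta^p$ divides $\Delta$. This is absurd, since $\Delta$ is a nonconstant
polynomial mod $p$.
\end{proof}

\subsection{Level structures for $p=5$ and $p=7$}
For the rest of the paper, $p$ is $5$ or $7$. The \emph{cusp} is the closed locus in
$M^\natural$ where $f$ has an $n$-fold root. In characteristic $p$ it is a single point,
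which is ordinary. Let $M^\flat\subset M^\natural$ be its complement.

\begin{proposition}\label{stackS}
There is a smooth separated Deligne--Mumford stack $S$ over $\Z_p$, with a map
$\pi\colon S\to M^\flat$ which is an isomorphism over $M^\circ$, and an extension of
$\G=J[p^\infty]^\chi$ to $S$, such that:
\begin{enumerate}
\item $\G$ is the universal deformation at every point of characteristic $p$;
\item the formal group of $\G$ is pulled back from $M$;
\item $\pi_*$ is exact on quasi-coherent sheaves, and $\pi_*\cO_S=\cO$.
\end{enumerate}
\end{proposition}

The ring $\mathfrak o=\Z[\mu_n]$ is imaginary quadratic, and $p$ splits in it. Over $M^\circ$,
let $Y\subset J$ be the abelian subscheme on which $\mu_n$ acts through $\chi$ and
$\chi^{-1}$. It has dimension $n$, an action of $\mathfrak o$ of signature $(1,n-1)$, and a
polarization of degree prime to $p$. Moreover $Y[p^\infty]^\chi=\G$.

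\begin{lemma}\label{trait}
Consider a point of $M^\natural$ over a discrete valuation ring, with generic point in
$M^\circ$. After a finite extension, $Y$ has semiabelian reduction, and $dx/y$ generates the
$\chi$-part of the cotangent space of its N\'eron model. The reduction is an abelian variety
if and only if the closed point lies in $M^\flat$.
\end{lemma}
\begin{proof}
After an extension, a semistable model of \eqref{curve} is obtained by normalizing the
stable model of the line marked with $\infty$ and the roots of $f$ \cite{BW}. The components
of the latter correspond to discs containing clusters of roots. The top component is the
given $x$-line. Every smaller cluster has $k\leq n$ roots.

As one shrinks a disc containing $k$ roots, the valuation of $dx/y$ grows at the rate
$1-k/n\geq0$. So $dx/y$ is a section of the dualizing sheaf, and it is nonzero over the top
component. This gives the assertion on cotangent spaces.

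The nodes above a cluster of $k$ roots have stabilizer of order $n/\gcd(n,k)$ in $\mu_n$. If
no cluster has $k=n$, the faithful character $\chi$ does not occur in the homology of the
dual graph, so $Y$ has no toric part. If some cluster has $k=n$, then $dx/y$ has a nonzero
residue at the nodes above it, so $Y$ has a toric part.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{stackS}]
Let $\Sh$ be the moduli scheme over $\Z_p$ of polarized abelian schemes with
$\mathfrak o$-action of the above type, together with an $\mathfrak o$-linear level $3$ structure.
It is smooth and quasi-projective of relative dimension $n-1$. By Serre--Tate theory, its
$p$-divisible group $\G$ is everywhere a universal deformation \cite[Ch.~7]{BL}.

Let $\Pi=GL_n(\mathfrak o/3)$, and let $S_3^\circ\to M^\circ$ be the $\Pi$-cover of level $3$
structures on $Y$. Let $S_3$ be the normalization of $M^\flat$ in this cover, and put
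$S=S_3/\Pi$. There is a period map $S_3^\circ\to\Sh$.

\emph{Step 1: the period map extends to a proper quasi-finite map $S_3\to\Sh$.} Let $N$ be
the normalization of the closure of its graph in $S_3\times\Sh$. By Lemma~\ref{trait}, the
properness of $M^\natural$, and the valuative criterion, both projections of $N$ are proper.
By the same lemma and normality, the two pullbacks of $\omega$ to $N$ agree.

The line bundle $\omega$ has positive degree on complete curves in $S_3$, since it is ample on
$M^\natural$. The same is true on $\Sh$. Indeed, $\det\cH$ has degree zero on such a curve: in
characteristic zero it has a connection, and in characteristic $p$ the conjugate filtration
identifies it with its Frobenius pullback. So the ample determinant of the Hodge bundle has
degree $2\deg\omega$.

Consequently neither projection of $N$ contracts a curve. Zariski's main theorem gives
$N=S_3$, which completes this step.

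\emph{Step 2: the map $S_3\to\Sh$ is \'etale.} By purity of the branch locus, it suffices to
check this in codimension one. Every component of the special fiber of $S_3$ contains a point
above $P$, where the map is \'etale by Lemma~\ref{versal}. On $S_3^\circ\otimes\Q_p$ it is
\'etale because $\Wr$ is invertible.

There remain the divisors above $\Delta=0$. The singularity at a double root is
$y^n=x^2$. The local monodromy on $\cH$ is thus a complex reflection with eigenvalue
$-\zeta$, for a primitive $n$th root of unity $\zeta$. It has order $e$, and by Serre's lemma
it has the same order on $Y[3]$. So $S_3\to M^\flat$ has ramification index $e$ along these
divisors.

The connection extends over these divisors by Step 1, so the horizontal section $\delta$
extends as a generator. By Lemma~\ref{wronskian}, $\Wr$ vanishes along them to order
$(e-1)-ec=0$. Hence the map is \'etale there as well. This proves (1).

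\emph{Step 3: the formal group.} The two formal groups in (2) are isomorphic over $S_3^\circ$,
and by Step 1 the derivative of the isomorphism extends to an isomorphism over $S_3$. Writing
the isomorphism in terms of logarithms, its coefficients are regular on $S_3\otimes\Q_p$.
They are also regular at the generic points of the special fiber, and so everywhere. This
proves (2).

\emph{Step 4: tameness.} We have $\pi_*\cO_S=\cO$ by normality. For exactness, it suffices to
show that the inertia groups of $S_3\to M^\flat$ in characteristic $p$ have order prime to $p$.
An element of order $p$ in such a group gives an automorphism of order $p$ of the abelian
variety $Y$ at that point. By (2), it acts trivially on the identity component of $\G$. The
\'etale part of $\G$ has height less than $p-1$, so it has no automorphism of order $p$. The
automorphism is thus trivial on $\G$, hence on $Y[p^\infty]$ by the polarization, and hence on
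$Y$. This is a contradiction.
\end{proof}

\subsection{Filling in the cusp}
By Proposition~\ref{stackS}(1), Lurie's theorem (\cite[Th.~8.1.4]{BL}; see \cite{Davies} for a
proof) provides a sheaf $\otop$ of $E_\infty$-rings on the \'etale site of the $p$-completion
of $S$. Its values on affines are even and weakly periodic, with the formal group of $\G$.
Let $T'$ be its global sections. Completion at $P$ gives an $E_\infty$-map $T'\to EO$.

For any spectrum $W$, the spectrum $W\wedge T'/p^k$ is the global sections of
$W\wedge\otop/p^k$. To see this, first smash with $X$. By Proposition~\ref{stackS}(3), the
descent spectral sequence then involves only cohomology of an open substack of a weighted
projective stack. This vanishes above a fixed degree, so both sides commute with colimits in
$W$. The claim follows because $S^0$ lies in the thick subcategory generated by $X$.

The cusp has codimension $n-1\geq3$ in the special fiber. The descent spectral sequence
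therefore gives
\begin{equation}\label{ETprime}
E_*(T'/p^k)=g_*\cO_U/p^k\ \oplus\ \Sigma^{2-n}g_*\mathcal C_k,
\end{equation}
where $\mathcal C_k$ is the top local cohomology of $\cO/p^k$ at the cusp. Put
$R'=L_{K(1)}T'$. In the same way, $\pi_*R'$ is the sum of $D[a_1^{\pm1}]$ and of a part in
degrees congruent to $2-n$ mod $q$.

\begin{lemma}\label{cusp}
There is a map $R\to R'$ of $K(1)$-local $E_\infty$-rings which identifies $\pi_*R$ with
$D[a_1^{\pm1}]$.
\end{lemma}
\begin{proof}
We work $K(1)$-locally, with $p$-complete $\theta$-algebras. Let $L$ be the Adams summand, and
let $T_\zeta$ be the $E_\infty$-ring obtained by coning off the generator $\zeta$ of
$\pi_{-1}S^0$. By \cite{Hopkins}, $\pi_*T_\zeta=\pi_0T_\zeta[v_1^{\pm1}]$, where $\pi_0T_\zeta$ is
the free $\theta$-algebra on one class $w$. Moreover $L_0T_\zeta$ is a pro-Galois extension of
$\pi_0T_\zeta$ with group $1+p\Z_p$.

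Since $\pi_{-1}R'=0$, there is an $E_\infty$-map $T_\zeta\to R'$. Let $R_0$ be the free
$E_\infty$-$T_\zeta$-algebra on classes $x_3,\dots,x_p$ of degree zero, and map it to $R'$ by
$x_i\mapsto b_i$. Let $h(b)$ be the image of $w$ in $D=\pi_0R'$, and write $\theta(b_i)=h_i(b)$.
The classes
\[ y_0=w-h(x),\qquad y_i=\theta(x_i)-h_i(x) \]
map to zero. Let $R$ be obtained from $R_0$ by coning them off as an $E_\infty$-ring. Then
$R_0\to R'$ extends over $R$.

Modulo $p$, the ring $\pi_0R_0$ is polynomial on the classes $\theta^jw$ and $\theta^jx_i$. By a
triangular change of variables, it is also polynomial on the $x_i$ and the classes
$\theta^jy_0$, $\theta^jy_i$. So $L_0R_0$ is flat over the free $\theta$-algebra on the $y$'s. The
K\"unneth theorem shows that $L_0R$ is a pro-Galois extension of $\Z_p[x_3,\dots,x_p]^\wedge_p$
with group $1+p\Z_p$. Hence $\pi_*R=\Z_p[x_3,\dots,x_p]^\wedge_p[v_1^{\pm1}]$, and this maps
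isomorphically to $D[a_1^{\pm1}]$.
\end{proof}

\begin{proof}[Proof of the first assertion of Theorem~\ref{einfty}]
Form the $p$-complete $E_\infty$-ring $T''=T'\times_{R'}R$. The groups $E_*(R'/p^k)$ are obtained
from \eqref{ETprime} by inverting $v_1$, which does not change the second summand. By
Lemma~\ref{cusp}, $E_*(R/p^k)$ maps isomorphically to the first summand of $E_*(R'/p^k)$. The
Mayer--Vietoris sequence gives $E_*(T''/p^k)=g_*\cO_U/p^k$.

Let $Z''$ be the cofiber of $T''\to EO$. Then $Z''/p^k$ is $E$-local, with homology
$g_*\cQ/p^k$. Suppose $E_*W$ is sparse. Lemma~\ref{realize} and Proposition~\ref{injdim} apply to
each $Z''/p^k$, with $q-1-n\geq3$. Passing to the limit over $k$, we get
\[ [W,Z'']=\varprojlim_k\mathrm{Hom}_{E_*E}(E_*W,g_*\cQ/p^k),\qquad[\Sigma W,Z'']=0. \]
Taking $W=T$, the map $T\to EO$ lifts to $T''$. Taking $W=T\wedge T$ and $W=S^0$, the lift is a
ring map. It is an isomorphism on $E_*(-/p)$, so it identifies $T''$ with $T^\wedge_p$.

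By the gap theorem and the completeness of $eo$, we have $\tau_{\geq0}T^\wedge_p=eo$. The
connective cover of $T''$ is therefore the required $E_\infty$-ring.
\end{proof}

For $p\geq11$ we have constructed only a homotopy commutative multiplication on $eo_{p-1}$. We
do not determine the largest $k$ for which it refines to an $E_k$-structure.

\end{document}
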